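\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lattice Points]{Lattice points in almost every rotation of a smooth planar domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact planar domain with smooth boundary, and almost every rotation of it, we show that the lattice point remainder is $O(t^{71/114+\eps})$. For convex domains of finite type that satisfy a mild nondegeneracy condition we obtain $O(t^{5/9+\eps})$, which is far below the bounds known in the circle problem. The condition holds for noncircular ellipses, for the domains $x_1^\omega+x_2^\omega\leqslant 1$ with $\omega\geqslant4$ even, and for a generic domain of positive curvature.
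\end{abstract}

\maketitle

\section{Introduction}

The lattice point problem for a compact domain $\B\subset\R^2$ asks for the order of
\[
P_\B(t)=\#(t\B\cap\Z^2)-\textrm{area}(\B)t^2,\qquad t\geqslant1 .
\]
For a smooth boundary of nonzero curvature the classical exponent is $2/3$, and the conjectured one is $1/2+\eps$. Huxley~\cite{Hux} reached $131/208=0.6298\ldots$. For the disc, Li and Yang~\cite{LY} obtained $0.6289\ldots$ (see \cite{GJWY} for other curves), and Cen, Gao, Zhang, and Zhang~\cite{CGZZ} recently obtained $209/335=0.6238\ldots$.

Points of curvature zero can make the remainder much larger. For the domain $x_1^\omega+x_2^\omega\leqslant1$, with $\omega\geqslant4$ even, Randol~\cite{Ran} found the exact exponent $1-1/\omega$. This effect disappears for most rotations $\B_\theta$ of $\B$ by an angle $\theta$. Colin de Verdi\`ere~\cite{CdV} proved $P_{\B_\theta}(t)=O_\theta(t^{2/3})$ for a.e.\ $\theta$ if the boundary is of finite type, that is, if its curvature vanishes only to finite order. Up to a logarithm this remains true for all convex domains \cite{BCIPT}. For analytic boundaries M\"uller and Nowak~\cite{MN} found an exponent in $[7/11,2/3)$ that depends on the type. The first saving independent of the type is due to Guo~\cite{Guo1}, who proved for convex domains of finite type that
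\begin{equation}\label{guo}
P_{\B_\theta}(t)=O_\theta(t^{2/3-\zeta})\quad\textrm{for a.e.\ $\theta$},
\end{equation}
with $\zeta=1/3831$. In \cite{Guo2} he obtained $\zeta=1/2859$, and every smaller $\zeta$ for all smooth convex domains. See \cite{Sch} for a recent survey.

Our first result gives \eqref{guo} for every $\zeta<5/114$, without convexity or finite type.

\begin{theorem}\label{thm1}
If $\B$ is a compact planar domain with smooth boundary, then for every $\eps>0$
\[
P_{\B_\theta}(t)=O_{\theta,\eps}(t^{71/114+\eps})\quad\textrm{for a.e.\ $\theta$}.
\]
\end{theorem}

Here $71/114=0.6228\ldots$ is smaller than all the proved exponents above. Any statement of this generality contains the circle problem, in which rotation has no effect. Our main point is that for most other domains rotation gives a large further gain.

Let $\B$ be convex and of finite type. Write $\varrho(\vartheta)$ for the radius of curvature at the point where the counterclockwise unit tangent is $(\cos\vartheta,\sin\vartheta)$. We say that $\B$ has \emph{order at most $m$} if, on the set where $\varrho$ is finite, every zero of $(\log\varrho)''$ has multiplicity at most $m$. The function $(\log\varrho)''$ vanishes identically only on arcs of circles and logarithmic spirals.

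\begin{theorem}\label{thm2}
Let $\B$ be a compact convex planar domain with smooth boundary of finite type, and of order at most $m$. Then for every $\eps>0$
\[
P_{\B_\theta}(t)=O_{\theta,\eps}(t^{\gamma(m)+\eps})\quad\textrm{for a.e.\ $\theta$},\qquad
\gamma(m)=\max\Big(\frac59,\frac{71(m+2)}{114m+435}\Big).
\]
In particular the exponent is $5/9$ whenever $m\leqslant13$, whatever the type.
\end{theorem}

Randol's domains have order $0$. Noncircular ellipses and generic domains of positive curvature have order $1$. Every analytic convex domain other than a disc has finite order, and so has an exponent below $71/114$. These facts are checked in Remarks~\ref{examples}. Both theorems are consequences of a maximal estimate that is also uniform over translations.

\begin{theorem}\label{thm3}
Let $\gamma=71/114$ under the hypotheses of Theorem~\ref{thm1}, and $\gamma=\gamma(m)$ under those of Theorem~\ref{thm2}. Then for every $\eps>0$
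\[
\sup_{t\geqslant1}\,\sup_{x\in\R^2}t^{-\gamma-\eps}\big|\#((t\B_\theta+x)\cap\Z^2)-\textrm{\upshape area}(\B)t^2\big|\in L^1(S^1).
\]
\end{theorem}

We do not reach the conjectured exponent $1/2$, and we do not treat nonsmooth boundaries.

The similar copies of an arc form a four-parameter family. Where $(\log\varrho)''\neq0$ this family looks locally like the family of cubic polynomials, so decoupling for the twisted cubic \cite{BDG} controls the twelfth moment of the remainder. Very short arcs are indistinguishable from parabolas, and for these we continue to decouple on the space of all affine lattices.

Several ideas come from earlier work. Iterated decoupling for families of curves is a method of local smoothing theory; see Pramanik and Seeger~\cite{PS}, and Chen, Guo, and Yang~\cite{CGY}, whose multi-parameter cinematic curvature corresponds to our condition on $\varrho$. Our weighted inequality is a form of the refined decoupling of Guth, Iosevich, Ou, and Wang~\cite{GIOW}; compare \cite{CLPY}. Comparing parabolic arcs modulo $SL_2(\Z)$ underlies the Bombieri--Iwaniec--Mozzochi method \cite{IM,Hux}, into which Bourgain~\cite{Bou} introduced decoupling. Affine lattices viewed from a parabola appear in Elkies and McMullen~\cite{EM}, and the exchange of a cubic term for a shear is also used in \cite{CXY}. At low frequencies we rely, as does \cite{CGZZ}, on Vinogradov's mean value theorem, here through an estimate of Heath-Brown~\cite{HB}.

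{\it Notations:} We set $e(y)=\exp(2\pi iy)$ and $\widehat F(\xi)=\int F(x)e(-\langle x,\xi\rangle)\,dx$. The rotation by $\theta$ is $R_\theta$, and $D_\delta=\diag(\delta^{-1},\delta^{-2})$. We write $f\lesssim g$ for $|f|\leqslant Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. A \emph{bump} is a smooth function supported in a ball of radius $O(1)$ about the origin, each of whose derivatives is $O(1)$. An affine map is \emph{bounded} if it and its inverse have coefficients $O(1)$. We fix a smooth $\chi\geqslant0$, supported in $(-1,1)$, with $\sum_{j\in\Z}\chi(u-j)=1$.

{\it Structure of the paper:} In \S\ref{lat} we introduce a weight on affine lattices and bound its mean along a curve. One step of decoupling is isolated in \S\ref{dec}. We iterate it for the parabola in \S\ref{par} and for families of curves in \S\ref{fam}. Theorem~\ref{thm3} is proved in \S\ref{main}. The appendix states the results that we quote.

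\section{Some Facts about Lattices}\label{lat}

A \emph{grid} is a translate of a lattice in $\R^2$. Let $d(\Lambda)$ be its density and $\lambda(\Lambda)$ the least distance between two of its points. Put
\[
\HH(\Lambda)=d(\Lambda)^{-1}\lambda(\Lambda)^{-2},\qquad \D(F,\Lambda)=\sum_{n\in\Lambda}F(n)-d(\Lambda)\int F .
\]
Then $\HH\gtrsim1$, and $\D(F,\Lambda)=\D(F\circ N^{-1},N\Lambda)$ for every invertible affine map $N$. We call $\Lambda$ \emph{balanced} if $\HH(\Lambda)\leqslant2$. A balanced lattice of density $\tau^2$ is $\tau^{-1}B\Z^2$, with $B$ in a fixed compact subset of $SL_2(\R)$.

\begin{lemma}\label{height}
{\upshape(i)} Every lattice $\Lambda$ has a balanced sublattice of index $O(\HH(\Lambda))$.

{\upshape(ii)} If $\Lambda$ is a balanced lattice and $L\in GL_2(\R)$, then
\[
\int_0^{2\pi}\HH(LR_\theta\Lambda)\,d\theta\lesssim\log(2\|L\|\|L^{-1}\|).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{height}]
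(i) Take a reduced basis $b_1,b_2$. Thus $\lambda(\Lambda)=|b_1|\leqslant|b_2|$, and the angle between the two vectors lies in $[\pi/3,2\pi/3]$. Replace $b_1$ by $\lceil|b_2|/|b_1|\rceil b_1$.

(ii) Since $\HH$ is invariant under similarities, we may assume $d(\Lambda)=1$ and $L=\diag(a^{-1},a)$ with $a\geqslant1$. If $0\neq n\in\Lambda$ and $|LR_\theta n|\leqslant r$, then $|n|\leqslant ar$ and $\theta$ lies in a set of measure $O(r/(a|n|))$. Summing over $n$ shows that $\{\theta:\lambda(LR_\theta\Lambda)\leqslant r\}$ has measure $O(r^2)$. Now sum over dyadic $r$ with $a^{-1}\lesssim r\lesssim1$.
\end{proof}

Our weights are built from
\[
W(\Lambda)=\lambda(\Lambda)^{-2}+(1+\dist(0,\Lambda))^{-4}.
\]
It satisfies
\begin{equation}\label{W}
W(\Lambda)\gtrsim d(\Lambda),\qquad W(N\Lambda)\asymp W(\Lambda)\quad\textrm{if $N$ is bounded}.
\end{equation}

\begin{lemma}\label{cell}
If $|F(n)|+|\nabla F(n)|\leqslant(1+|n|)^{-5}$ on $\R^2$, then for every grid $\Lambda$
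\[
\sum_{n\in\Lambda}F(n)\lesssim W(\Lambda)^{1/2}+d(\Lambda)\Big|\int F\Big| .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cell}]
Take a reduced basis as above. If $|b_1|>1$, the points are $1$-separated and the sum is $O((1+\dist(0,\Lambda))^{-3})$. If $|b_1|\leqslant1<|b_2|$, each unit disc contains $O(1/|b_1|)$ points. If $|b_2|\leqslant1$, comparison with the integral over each cell gives $\D(F,\Lambda)\lesssim d(\Lambda)|b_2|\asymp1/|b_1|$.
\end{proof}

The following map magnifies a graph at one of its points:
\[
N^\phi_{u,\delta}(n)=D_\delta\big(n_1-u,\;n_2-\phi(u)-\phi'(u)(n_1-u)\big).
\]

\begin{lemma}\label{mean}
Let $c\in(0,1)$ be fixed, and let $\phi'\lesssim1$ and $\phi''\asymp1$ on $[-2c,2c]$. If $\Lambda$ is balanced of large density $\tau^2$ and $\tau^{-1}\leqslant\ell\leqslant c$, then
\[
\ell^{-1}\int_{-c}^cW(N^\phi_{u,\ell}\Lambda)\,du\lesssim(\tau^2\ell^2+\tau^{2/3})\log\tau .
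\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{mean}]
Put $\phi'(u)=\tan\theta$, so that $d\theta\asymp du$. For $\tau^{-1}\leqslant\delta\leqslant1$ the linear part of $N^\phi_{u,\delta}$ is a bounded matrix times $D_\delta R_{-\theta}$. Lemma~\ref{height}(ii) gives
\begin{equation}\label{short}
\delta^{-1}\int_{-2c}^{2c}\lambda(N^\phi_{u,\delta}\Lambda)^{-2}\,du\lesssim\tau^2\delta^2\log\tau .
\end{equation}
With $\delta=\ell$ this takes care of the first term of $W$.

For $1\leqslant r\leqslant c/\ell$, let $Z_r$ count the $n\in\Lambda$ with $|n_1|\leqslant2c$ and $n_2-\phi(n_1)\lesssim r^2\ell^2$. Take $\delta=\max(r\ell,\tau^{-2/3})$. Each such $n$ has $N^\phi_{u,\delta}(n)=O(1)$ whenever $|u-n_1|\leqslant\delta$. A disc of radius $O(1)$ contains $O(1+\lambda^{-2})$ points of a grid. Hence \eqref{short} yields
\[
Z_r\lesssim\delta^{-1}+\tau^2\delta^2\log\tau\lesssim r^2(\tau^2\ell^2+\tau^{2/3})\log\tau .
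\]
The set of $u\in[-c,c]$ with $\dist(0,N^\phi_{u,\ell}\Lambda)\leqslant r$ has measure $O(r\ell Z_r)$. So the second term of $W$ contributes $O(1+\sum_rr^{-3}Z_r)$, with $r$ dyadic.
\end{proof}

\section{A Weighted Decoupling Inequality}\label{dec}

In \S\S\ref{dec}--\ref{fam}, $\eta>0$ is small and fixed, $\tau$ is large, and
\[
A=\lceil\tau^\eta\rceil,\qquad R=A^4 .
\]
Implicit constants may depend on $\eta$. We write $f\lessapprox g$ if $f\lesssim A^Cg$ with an \emph{absolute} constant $C$. A quantity is \emph{negligible} if it is $O(\tau^{-K})$ for every $K$. A function $\Psi$ on $\R$ is \emph{narrow} if $\widehat\Psi$ is supported in an interval of length $O(A^{-3})$ inside $\{|\xi|\asymp1\}$, and $\widehat\Psi^{(j)}\lesssim_jA^{3j}$ for all $j\geqslant0$. In that case $\Psi'$ is narrow too, and $\Psi(y)\lesssim_K(1+|y|/A^3)^{-K}$. In particular $\Psi(y)$ is negligible for $|y|\geqslant R$.

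\begin{lemma}\label{step}
Let $k\in\{2,3\}$, $\Gamma(u)=(u,\ldots,u^k)$, and $Q=[-R,R]^k$. Let $\Psi$ be narrow. For $0\leqslant j<A$ and $v\in2Q$ let
\[
F_j(v)=\sum_{n\in S_j}b_n(v)\Psi\big(y_n-\langle v,\Gamma(u_n)\rangle+E_n(v)\big),
\]
where $\#S_j\leqslant\tau^{O(1)}$, $u_n=j/A+O(1/A)$, $y_n$ and $E_n$ are real, and
\begin{equation}\label{slow}
|\partial^\nu b_n|+|\partial^\nu E_n|\lesssim_\nu R^{-|\nu|}\quad\textrm{for all multi-indices $\nu$}.
\end{equation}
Let $g_j\geqslant\tau^{-O(1)}$ be functions with $g_j(v)\asymp g_j(0)$ on $2Q$. Then, up to a negligible error,
\[
\int_Q\Big|\sum_jF_j\Big|^{12}\Big(\sum_jg_j\Big)^{-5}\lesssim A^{\eta+3(3-k)}\sum_j\int_{2Q}|F_j|^{12}g_j^{-5}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
Let $\psi$ be a bump supported in $(-2,2)^k$ and equal to $1$ on $[-1,1]^k$. Write $\Psi$ as a Fourier integral, and fix $\xi_0$ in the support of $\widehat\Psi$. By \eqref{slow}, the Fourier transform of $\psi(v/R)b_n(v)e(\xi E_n(v))$ at $\zeta$ is $O_K(R^k(1+R|\zeta|)^{-K})$. Since $RA^{-3}=A$, the frequencies $|\zeta|\geqslant A^{-3}$ contribute negligibly in $L^{12}$. After their removal, $\psi(v/R)F_j(v)$ has Fourier support within $O(A^{-3})$ of $\{-\xi_0\Gamma(u):u=j/A+O(1/A)\}$. Apply Lemma~\ref{BDG}, and then H\"older's inequality in the form
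\[
\Big(\sum_ja_j^2\Big)^6\leqslant\Big(\sum_jg_j(0)\Big)^5\sum_ja_j^{12}g_j(0)^{-5},\qquad a_j=\|F_j\|_{L^{12}(2Q)}.\qedhere
\]
\end{proof}

\section{The Twelfth Moment for the Parabola}\label{par}

Let $\nu_d$ be the probability measure on grids of density $d$ that is invariant under affine maps of determinant one. An affine map $N$ of positive determinant carries $\nu_d$ to $\nu_{d/\det N}$. Put $q(n)=n_2-n_1^2/2$, and write $N_{u,\delta}$ for $N^\phi_{u,\delta}$ when $\phi(u)=u^2/2$. Then $q\circ N_{u,\delta}=\delta^{-2}q$. A \emph{standard interval} is one of the form $[j\delta,(j+1)\delta)$, where $j\in\Z$ and $\delta$ is a power of $1/A$. It has $A$ standard \emph{children} of length $\delta/A$.

\begin{proposition}\label{parabola}
Let $R^2\leqslant Y\leqslant\tau^2$ and $\tau^{-1}\leqslant d\leqslant\tau^2$. Let $\ell$ be the smallest power of $1/A$ with $Y\ell^2\geqslant R^2$. Let $\mathcal S$ be a set of functions $\sigma(n,\xi)$, supported in $\{|n|\leqslant10,\ |\xi|\asymp1\}$, that satisfy $\partial_n^\nu\partial_\xi^j\sigma\lesssim_{\nu,j}A^{3j}$ uniformly. Put
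\[
f^*(\Lambda)=\sup_{\sigma\in\mathcal S}\Big|\sum_{n\in\Lambda}\int\sigma(n,\xi)e(\xi Yq(n))\,d\xi\Big|,\qquad
g^*(\Lambda)=\ell^{-1}\int_{-20}^{20}W(N_{u,\ell}\Lambda)\,du .
\]
Then
\[
\int_{\lambda(\Lambda)\geqslant\tau^{-2}}(f^*)^{12}(g^*)^{-5}\,d\nu_d\lessapprox d/Y .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{parabola}]
{\bf Step 1.} We remove the supremum. Split $\sigma$ into $O(A^3)$ pieces by the factors $\chi(A^3\xi-j)$. Expand each piece in a Fourier series in $(n,A^3\xi-j)$ on a fixed box, and multiply by a fixed cut-off of product form. The coefficients decay rapidly, uniformly on $\mathcal S$. Therefore
\[
f^*\leqslant\sum_j\sum_{i\in\Z^3}(1+|i|)^{-4}|f_{j,i}|,
\]
where each $f_{j,i}$ has the form
\[
f(\Lambda)=\sum_{n\in\Lambda}\beta(n)\Psi(Yq(n)).
\]
Here $\beta$ is a bump supported in $[-11,11]^2$ and $\Psi$ is narrow, uniformly in $i$ and $j$. By Minkowski's inequality it suffices to treat one such $f$.

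For a standard interval $I\subset[-20,20)$ with $\ell\leqslant|I|\leqslant1$, let $\chi_I(n)=\sum_{j\ell\in I}\chi(n_1/\ell-j)$. Let $f_I$ be $f$ with $\beta$ replaced by $\chi_I\beta$, and put
\[
g_I(\Lambda)=\ell^{-1}\int_IW(N_{u,\ell}\Lambda)\,du,\qquad
M_C(I)=\int_{\lambda(\Lambda)\geqslant\tau^{-C}}|f_I|^{12}g_I^{-5}\,d\nu_d .
\]
We have to bound $M_2(I)$ for $|I|=1$.

{\bf Step 2.} Let $I=[u_0,u_0+\delta)$ with $\delta>\ell$, and let $I_j$ be its children. We claim that for each $C$ there is a $C'$ such that, up to a negligible error,
\begin{equation}\label{rec}
M_C(I)\lesssim A^\eta\sum_jM_{C'}(I_j).
\end{equation}
Put $N=N_{u_0,\delta}$ and $Z=Y\delta^2\geqslant R^2$. For $v\in2Q\subset\R^3$ define
\[
h_v=N^{-1}\exp(X_v/Z)N,\qquad X_v=\begin{pmatrix}2v_2/3&2v_3\\-v_1&-2v_2/3\end{pmatrix}.
\]
Each $h_v$ preserves $\nu_d$ and changes $\lambda$ by a factor at most $\tau^{O(1)}$. Fix a grid with $\lambda(\Lambda)\geqslant\tau^{-O(1)}$. We check that Lemma~\ref{step} applies, with $k=3$, to $f_{I_j}(h_v\Lambda)$ and $g_{I_j}(h_v\Lambda)$.

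With a negligible error we keep only those $n\in\Lambda$ for which $\chi_{I_j}(h_vn)\neq0$ and $|Yq(h_vn)|\leqslant R$ for some $v\in2Q$. There are at most $\tau^{O(1)}$ of them. For these, $n'=Nn$ has first coordinate $u_n=j/A+O(1/A)$, and $q(n')\lesssim R/Z$. A computation gives
\[
\langle\nabla q(n'),X_vn'\rangle=-\langle v,\Gamma(u_n)\rangle-q(n')(2v_3u_n+2v_2/3).
\]
Hence $Yq(h_vn)=Yq(n)-\langle v,\Gamma(u_n)\rangle+E_n(v)$, where
\[
E_n(v)=-q(n')(2v_3u_n+2v_2/3)+ZG_n(v/Z).
\]
The function $G_n$ has bounded derivatives and vanishes at $0$ together with its gradient. As $Z\geqslant R^2$, $E_n$ satisfies \eqref{slow}. So does $b_n(v)=(\chi_{I_j}\beta)(h_vn)$, because each derivative contributes a factor $O(\delta/(\ell Z))=O(R^{-2})$.

For $u\in I$, the map $N_{u,\ell}h_vN_{u,\ell}^{-1}$ differs from the identity by $O((\delta/\ell)^2R/Z)=O(1/R)$. By \eqref{W} the weights are as required. Now integrate the conclusion of Lemma~\ref{step} over $\{\lambda(\Lambda)\geqslant\tau^{-C_1}\}$, with $C_1$ large in terms of $C$. The invariance of $\nu_d$ gives \eqref{rec}.

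{\bf Step 3.} Let $|I|=\ell$ and $u\in I$. The integral of $\chi_I\beta\,\Psi(Yq)$ is negligible, by integration by parts in $n_2$. Since $R^2\leqslant Y\ell^2\leqslant A^2R^2$, Lemma~\ref{cell} in the coordinates $N_{u,\ell}$ gives $|f_I(\Lambda)|^2\lessapprox W(N_{u,\ell}\Lambda)$. Thus $|f_I|^2\lessapprox g_I$, and Lemma~\ref{siegel} gives
\[
M_C(I)\lessapprox\int|f_I|^2\,d\nu_d\lesssim d\ell/Y .
\]
At most $1/\eta$ applications of \eqref{rec} lead from length $1$ to length $\ell$. Their total loss is $O(A)$, and the proposition follows.
\end{proof}

\section{Estimate of Sums along Families of Curves}\label{fam}

Let $0\leqslant\mu\leqslant1$. A \emph{$\mu$-family} is a real function $\phi_s(u)$, defined for $(u,s)$ in a fixed neighborhood of $0$ and with bounded derivatives of all orders, such that
\begin{equation}\label{family}
\begin{gathered}
\phi_s(0)=\phi_s'(0)=0,\qquad\phi_s''(0)=1,\\
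\partial_{u,s}^\nu\partial_s\phi_s(u)\lesssim_\nu\mu\quad\textrm{for all $\nu$},\qquad|\partial_s\phi_s'''(0)|\gtrsim\mu .
\end{gathered}
\end{equation}
A $0$-family is a single curve. Below, $c_0>0$ is sufficiently small in terms of the constants in this definition.

\begin{proposition}\label{local}
Let $\phi_s$ be a $\mu$-family, and let $\beta(n,s)\geqslant0$ be a bump supported in $|(n,s)|\leqslant c_0$. Let $F_s(n)$ be $\beta(n,s)$ times the indicator of $\{n_2\geqslant\phi_s(n_1)\}$ or of $\{n_2>\phi_s(n_1)\}$. If $\Lambda$ is a balanced lattice of density $\tau^2\geqslant1$, then
\[
\int\sup_{x\in\R^2,\ 1/4\leqslant t\leqslant4}\big|\D(F_s,t^{-1}(\Lambda-x))\big|\,ds\lesssim_\eps\tau^\eps V,\qquad
V=\min\big(\tau^{71/114},\,\tau^{5/9}\mu^{-1/18}\big).
\]
\end{proposition}

We deduce this from two lemmas, which are proved afterwards. Write $z=(x,t,s)$ and $\phi(u,z)=x_2+t\phi_s((u-x_1)/t)$. For a narrow $\Psi$ and a bump $b(n,t,s)$ supported in $|n|\leqslant c_0$, put
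\[
F_z(n)=b\Big(\frac{n-x}t,t,s\Big)\Psi\big(Y(n_2-\phi(n_1,z))\big),\qquad f(z)=\sum_{n\in\Lambda}F_z(n).
\]
The function $f$ is $\Lambda$-periodic in $x$. If $Y\geqslant\tau$, it differs negligibly from $\D(F_z,\Lambda)$. In both lemmas $x$ is arbitrary and $|t-1|,|s|\leqslant c_0$.

\begin{lemma}\label{high}
If $\tau\leqslant Y\leqslant\tau^{3/2}$, then
\[
\int\sup_{x,t}|f|^{12}\,ds\lessapprox Y^2\min(\mu^{-1},Y)\,(\tau^2/Y+\tau^{2/3})^5 .
\]
\end{lemma}

\begin{lemma}\label{low}
If $Y\geqslant1$, then $\D(F_z,\Lambda)\lessapprox Y^{1/2}$. If also $Y\leqslant\tau^{24/19}$, then $\D(F_z,\Lambda)\lessapprox\tau^{71/114}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{local}]
We may assume that $\tau$ is large. After splitting the range of $t$ and rescaling $\Lambda$, we may also assume $|t-1|\leqslant c_0$. Let $\psi\geqslant0$ be a Schwartz function of integral $1$, with $\widehat\psi$ supported in $[-1,1]$. Put
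\[
Y_1=\tau^2/V,\qquad\Theta_\pm(y)=\int_{-\infty}^{Y_1y\pm A}\psi .
\]
Up to negligible errors, the indicators of $[0,\infty)$ and $(0,\infty)$ lie between $\Theta_-$ and $\Theta_+$. Also $\int(\Theta_+-\Theta_-)=2A/Y_1$. So we may replace the indicator in $F_s((n-x)/t)$ by $\Theta_\pm(n_2-\phi(n_1,z))$, at a cost $O(AV)$.

A dyadic partition of the frequencies gives
\[
\Theta_\pm(y)=\Theta_0(y)+\sum_{1\leqslant Y=2^j\leqslant2Y_1}\Psi_Y(Yy),\qquad
\widehat{\Psi_Y}(\xi)=\frac{\chi_1(\xi)}{2\pi i\xi}\,\widehat\psi\Big(\frac{Y\xi}{Y_1}\Big)e\Big(\pm\frac{AY\xi}{Y_1}\Big).
\]
Here $\chi_1$ is a fixed bump supported in $1/2\leqslant|\xi|\leqslant2$, and $\Theta_0$ has bounded derivatives. By Poisson summation $\Theta_0$ contributes $O(1)$. Each $\Psi_Y$ is a sum of $O(A^3)$ narrow functions. It remains to show that each of these contributes $\lessapprox V$.

Suppose $V=\tau^{71/114}$. Lemma~\ref{low} covers $Y\leqslant\tau^{24/19}$. For $\tau^{24/19}\leqslant Y\leqslant2\tau^{157/114}$, Lemma~\ref{high} and H\"older's inequality give the bound
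\[
\tau^{5/6}Y^{-1/6}+\tau^{5/18}Y^{1/4}\lesssim\tau^{71/114}+\tau^{851/1368}\lesssim V .
\]
Otherwise $V^{3/2}=\tau^{5/6}\mu^{-1/12}$ and $\tau^{5/9}\leqslant V\leqslant\tau^{2/3}$. Lemma~\ref{low} covers $Y\leqslant V^2$. For $V^2\leqslant Y\leqslant2Y_1$, Lemma~\ref{high} gives the bound
\[
\mu^{-1/12}\big(\tau^{5/6}Y^{-1/4}+\tau^{5/18}Y^{1/6}\big)\lesssim V+V^{4/3}\tau^{-2/9}\lesssim V .
\]
Finally, take $\eta$ small in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{high}]
Let $\delta_0$ be the largest power of $1/A$ with $Y\delta_0^3\leqslant1$, and let $\ell$ be the smallest one with $Y\ell^2\geqslant R^2$. For small $\eta$ we have $\tau^{-1}\leqslant\ell\leqslant\delta_0\leqslant1/R$. Let $\Omega$ be the ball of radius $3c_0$ about $z=(0,0,1,0)$. For $z\in\Omega$ only points with $n_1=O(c_0)$ occur in $f$. Cover this range by standard intervals of length $1/R$, and consider their descendants $I$ of length at least $\delta_0$. Put
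\begin{gather*}
f_I(z)=\sum_{j\delta_0\in I}\sum_{n\in\Lambda}\chi(n_1/\delta_0-j)F_z(n),\\
g_I(z)=\sum_{j\delta_0\in I}\ell^{-1}\int_{|u-j\delta_0|\leqslant30\delta_0}W\big(N^{\phi(\cdot,z)}_{u,\ell}\Lambda\big)\,du,\qquad
M(\delta)=\sum_{|I|=\delta}\int_\Omega|f_I|^{12}g_I^{-5}\,dz .
\end{gather*}

{\bf Step 1.} Fix $s$. By periodicity, $\sup_{x,t}|f|$ is attained at $\gtrsim\tau^2$ points with $|x|\leqslant c_0$ that differ by vectors of $\Lambda$. The cubes of side $1/Y$ about these points have bounded overlap. Sobolev's inequality on the cubes gives
\[
\int\sup_{x,t}|f|^{12}\,ds\lesssim Y^3\tau^{-2}\int_\Omega\big(|f|^{12}+|Y^{-1}\nabla_{x,t}f|^{12}\big)\,dz .
\]
Each component of $Y^{-1}\nabla_{x,t}f$ is a sum of two functions of the same form as $f$. By Lemma~\ref{mean}, $g_I\lessapprox\tau^2/Y+\tau^{2/3}$. It therefore suffices to prove
\begin{equation}\label{goal}
M(1/R)\lessapprox\min(\mu^{-1},Y)\,\tau^2/Y .
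\end{equation}

{\bf Step 2.} We introduce coordinates adapted to $I=[u_0,u_0+\delta)$. Write
\[
\phi(u_0+w,z)=a_0+a_1w+a_2w^2+w^3\Phi .
\]
At $u_0=0$, $x=0$, $t=1$, the matrix $\partial(a_0,a_1,a_2)/\partial(x_2,x_1,t)$ is triangular with diagonal $1,-1,-1/2$. As $c_0$ is small, $(a,s)$ is a coordinate system near $\Omega$ with Jacobian $\asymp1$, and we regard $\Phi$ as a function $\Phi(w,a,s)$.

By \eqref{family} and implicit differentiation, all derivatives of $\Phi$ are $O(1)$, while $\partial_s\Phi$ and all its derivatives are $O(\mu)$. This includes derivatives in $u_0$. If $u_0=0$ and $a=(0,0,1/2)$, then $x=0$ and $t=1$ for every $s$, so $\partial_s\Phi(0,a,s)=\partial_s\phi_s'''(0)/6$. Consequently $|\partial_s\Phi(0,a,s)|\asymp\mu$ throughout.

{\bf Step 3.} Let $\delta_0<\delta\leqslant1/R$. Take $k=3$ if $\mu Y\delta^3\geqslant R^2$, and $k=2$ otherwise. We claim that, up to a negligible error,
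\begin{equation}\label{rec2}
M(\delta)\lesssim A^{\eta+3(3-k)}M(\delta/A),
\end{equation}
where on the right the radius of $\Omega$ is increased by $O(1/R)$.

Given a point $(a,s)$, let $z(v)$ have coordinates $(a_0,a_1+h_1v_1,a_2+h_2v_2,s+h_3v_3)$, where
\[
h_1=\frac1{Y\delta},\qquad h_2=\frac1{Y\delta^2},\qquad h_3=\frac1{Y\delta^3\partial_s\Phi(0,a,s)} .
\]
All terms containing $v_3$ are omitted if $k=2$. Note that $h_i\lesssim R^{-2}$. With $u_n=(n_1-u_0)/\delta$ we have
\begin{gather*}
Y(n_2-\phi(n_1,z(v)))=Y(n_2-\phi(n_1,z(0)))-\langle v,\Gamma(u_n)\rangle+E_n(v),\\
E_n(v)=u_n^3\big(v_3-Y\delta^3[\Phi(\delta u_n,z(v))-\Phi(\delta u_n,z(0))]\big).
\end{gather*}
Here $E_n(0)=0$. On $2Q$ its derivatives in $v_1$ and $v_2$ are $O(\delta)$, and
\[
\partial_{v_3}E_n=u_n^3\Big(1-\frac{\partial_s\Phi(\delta u_n,z(v))}{\partial_s\Phi(0,z(0))}\Big)\lesssim\delta+R^{-1}\lesssim R^{-1}.
\]
Derivatives of order $j\geqslant2$ are $O(R^{-2(j-1)})$. So $E_n$ satisfies \eqref{slow}. The amplitudes satisfy it as well, since $h_i\lesssim R^{-2}$.

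For $u-u_0\lesssim\delta$, the passage from $z(0)$ to $z(v)$ changes $\phi(u,z)$ by $O(R/Y)=O(\ell^2)$, and $\partial_u\phi(u,z)$ by $O(R/(Y\delta))=O(\ell)$. Thus $N^{\phi(\cdot,z)}_{u,\ell}$ changes by composition with a bounded map. By \eqref{W}, Lemma~\ref{step} applies to the children of $I$.

Fix $a_0$, and also $s$ if $k=2$. Cover the corresponding slice of $\Omega$ by boxes $z(Q)$ whose doubles have bounded overlap. This is possible because corresponding sides of any two boxes are comparable. Summing over the boxes and integrating over the slices proves \eqref{rec2}.

The steps with $k=2$ have $A^{-3}<Y\delta_0^3<Y\delta^3\leqslant\min(R^2/\mu,Y)$. Hence the product of their losses $A^3$ is $\lessapprox\min(\mu^{-1},Y)$. There are at most $1/\eta$ steps in all. So \eqref{goal} will follow once we show that, for each $s$ and each $I$ of length $\delta_0$,
\begin{equation}\label{last}
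\int|f_I|^{12}g_I^{-5}\,da\lessapprox\tau^2\delta_0/Y ,
\end{equation}
the integral being taken over the slice of the enlarged $\Omega$.

{\bf Step 4.} Let $\Pi(u)=a_0+a_1(u-u_0)+a_2(u-u_0)^2$ and $\alpha=(2a_2)^{1/3}=1+O(c_0)$. We introduce two auxiliary parameters $|w|\leqslant\delta_0$ and $|r|\leqslant1$. Put $p=(u_0+w,\Pi(u_0+w))$ and
\[
N(n)=D_{\delta_0}B(n-p),\qquad
B=\begin{pmatrix}1&r\\0&1\end{pmatrix}\begin{pmatrix}\alpha&0\\-\Pi'(p_1)/\alpha&1/\alpha\end{pmatrix}.
\]
Let $N_0$ be this map for $r=0$. Then $N$ is $N_0$ followed by the shear $(n_1,n_2)\mapsto(n_1+r\delta_0n_2,n_2)$, and
\[
Y(n_2-\Pi(n_1))=\alpha Y'q(N_0n),\qquad Y'=Y\delta_0^2 .
\]
Let $f^*$ and $g^*$ be as in Proposition~\ref{parabola}, with $Y'$, $\ell'=\ell/\delta_0$, and $d=\tau^2\delta_0^3$. We claim that, for a suitable class $\mathcal S$ and all $w,r$,
\begin{equation}\label{compare}
|f_I(z)|\leqslant f^*(N\Lambda)+\textrm{negligible},\qquad g_I(z)\gtrsim g^*(N\Lambda).
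\end{equation}

With a negligible error we may insert the factor $\chi(q(N_0n))$ in $f_I$. The amplitude then becomes a bump $\tilde b$ in $n'=Nn$, supported in $|n'|\leqslant10$. Since $Y\delta_0^3=Y'\delta_0\leqslant1$, the cubic remainder and the shear together give
\[
Y(n_2-\phi(n_1,z))=\alpha Y'q(n')+E(n'),
\]
where $E$ and its derivatives are bounded. The choice $\sigma(n',\xi)=\alpha^{-1}\tilde b(n')\widehat\Psi(\xi/\alpha)e(\xi E(n')/\alpha)$ proves the first inequality.

For the second, let $|u'|\leqslant20$ and $u=p_1+\delta_0u'/\alpha$. Then $|u-u_0|\leqslant30\delta_0$ and $N_{u',\ell'}N_0=\diag(\alpha,1/\alpha)N^\Pi_{u,\ell}$. At $u$ we have $\phi-\Pi\lesssim\delta_0^3\leqslant\ell^2$ and $\phi'-\Pi'\lesssim\delta_0^2\leqslant\ell$. The shear, conjugated by $N_{u',\ell'}$, differs from the identity by $O(\delta_0^3/\ell^2)$. Hence $N_{u',\ell'}N$ is $N^{\phi(\cdot,z)}_{u,\ell}$ followed by a bounded map, and \eqref{W} completes the proof of \eqref{compare}.

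Now give $(a,w,r)$ the measure $\delta_0^{-1}da\,dw\,dr$. The change of variables to $(p,\alpha,\Pi'(p_1),r)$ is injective, with Jacobian $\asymp1$. The last three variables are coordinates for $B$, which stays in a fixed compact subset of $SL_2(\R)$, and Haar measure has density $\asymp1$ in them. The point $p$ stays in a rectangle of size $O(\delta_0)\times O(1)$. As $\Lambda$ is balanced and $\delta_0\geqslant1/\tau$, this rectangle meets $O(\tau^2\delta_0)$ cells of $\Lambda$, and the map $B\mapsto B\Lambda$ has bounded multiplicity. It follows that the distribution of $B(\Lambda-p)$ is $\lesssim\nu_{\tau^2}$. So the distribution of $N\Lambda$ is $\lesssim\nu_d$. Also $\lambda(N\Lambda)\gtrsim1/\tau$. By \eqref{compare} and Proposition~\ref{parabola}, the left side of \eqref{last} is $\lessapprox d/Y'=\tau^2\delta_0/Y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{low}]
By periodicity we may assume $|x|\leqslant c_0$. Write $\phi(u)$ for $\phi(u,z)$ and $b(n)$ for the amplitude of $F_z$. With $\Lambda^*$ the dual lattice, Poisson summation gives $\D(F_z,\Lambda)=\tau^2\sum_{0\neq k\in\Lambda^*}\widehat{F_z}(k)$, where
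\[
\widehat{F_z}(k)=\int e(-k_1u-k_2\phi(u))\int b(u,\phi(u)+y)\Psi(Yy)e(-k_2y)\,dy\,du .
\]
The inner integral is $Y^{-1}b(u,\phi(u))\widehat\Psi(k_2/Y)$ plus an error. The error and its $u$-derivatives are $O_K(A^3Y^{-2}(1+\dist(k_2,Y\operatorname{supp}\widehat\Psi))^{-K})$. Stationary phase in $u$, or integration by parts where there is no critical point, now yields
\[
\widehat{F_z}(k)=Y^{-3/2}a(k/Y)e(-H(k))+O\big(A^3Y^{-5/2}(1+|k|/Y)^{-3}\big).
\]
Here $a,\nabla a\lessapprox1$, and $a$ is supported where $|k_2|\asymp1$ and $k_1/k_2\lesssim c_0$. The phase is $H(k)=k_2h(k_1/k_2)$ with $h(p)=\min_u(pu+\phi(u))$, so $-h''\asymp1$. Putting $\kappa=Y/\tau$, we get
\[
\D(F_z,\Lambda)=Y^{1/2}\kappa^{-2}\sum_{k\in\Lambda^*}a(k/Y)e(-H(k))+O(A^3).
\]
The sum has $O(\kappa^2)$ terms, which proves the first bound.

For the second bound we may assume $1\leqslant\kappa\leqslant\tau^{5/19}$. We sum in a nearly radial direction, in the spirit of M\"uller~\cite{Mul}. Taylor expansion in $p$ gives
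\[
\frac{d^6}{dy^6}\Big|_{y=0}H(py,1+y)=360\,h''(0)p^2+O(p^3).
\]
Fix a small $p_0>0$. Since $\Lambda^*$ is balanced, it contains a vector $k^*$ with $|k^*|\asymp\tau$ and $p_0\leqslant k_1^*/k_2^*\leqslant2p_0$. If $c_0$ is small enough, continuity and homogeneity give $|\langle k^*,\nabla\rangle^6H|\asymp Y\kappa^{-6}$ on two convex regions that contain the range of summation. Split the sum into $O(\kappa)$ progressions with difference $k^*$ and length $O(\kappa)$. Partial summation and Lemma~\ref{HB} give
\begin{align*}
\D(F_z,\Lambda)&\lessapprox Y^{1/2}\big((Y\kappa^{-6})^{1/30}+\kappa^{-1/30}+Y^{-1/90}\big)\\
&=\tau^{8/15}\kappa^{1/3}+\tau^{1/2}\kappa^{7/15}+Y^{22/45}\leqslant\tau^{59/95}+\tau^{71/114}+\tau^{176/285}.
\end{align*}
The middle term is the largest.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{main}

For large $T$ define the seminorm
\[
\|F\|_T=\int_0^{2\pi}\sup_{x\in\R^2,\ T\leqslant t\leqslant2T}\big|\D(F,x+t^{-1}R_\theta\Z^2)\big|\,d\theta .
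\]
It suffices to show that $\|1_\B\|_T\lesssim T^{\gamma+\eps}$ for every $\eps>0$, since we may then sum over dyadic $T$.

\begin{lemma}\label{piece}
Let $N$ be an affine map whose linear part $L$ satisfies $\|L\|,\|L^{-1}\|\leqslant T^{O(1)}$, and put $\tau=T|\det L|^{-1/2}$. Let $G\lesssim1$ be supported in a ball of radius $O(1)$.

{\upshape(i)} If $G$ is a bump, or if $\tau\lesssim1$, then $\|G\circ N\|_T\lesssim\log T$.

{\upshape(ii)} If $G$ is a nonnegative bump supported in $|n|\leqslant c_0/2$ times the indicator of the open or closed epigraph of a $0$-family, then $\|G\circ N\|_T\lesssim T^\eps(1+\tau)^{71/114}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{piece}]
By Lemma~\ref{height}(i), $T^{-1}LR_\theta\Z^2$ is a union of $O(\HH(LR_\theta\Z^2))$ cosets of a balanced lattice of density at most $\tau^2$. A coset contributes $O(1)$ if its density is $O(1)$. Otherwise we use Poisson summation in case (i), and Proposition~\ref{local} in case (ii). Then integrate in $\theta$ by Lemma~\ref{height}(ii).
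\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
{\bf Step 1.} By a partition of unity, $1_\B$ is a bump plus finitely many functions $F=b(u,y)1_{\{y\geqslant\varphi(u)\}}$ in rectangular coordinates, where $b\geqslant0$ is a bump and $\varphi$ is smooth. Call an interval $I$ \emph{regular with height $h_I$} if $T^{-O(1)}\leqslant|I|,h_I\lesssim1$, if $\varphi^{(j)}\lesssim_jh_I|I|^{-j}$ on $2I$ for all $j\geqslant2$, and if
\[
\textrm{either}\quad h_I|I|\lesssim T^{-2}\qquad\textrm{or}\qquad|\varphi''|\gtrsim h_I|I|^{-2}\quad\textrm{on $2I$}.
\]
Let $I$ be regular, and let $\psi_I\geqslant0$ be supported in $I$ with $\psi_I^{(j)}\lesssim_j|I|^{-j}$. Decompose $\psi_IF$ dyadically according to the size $h\geqslant h_I$ of $y-\varphi(u)$, with one last piece on which $y-\varphi(u)\lesssim h_I$. Each piece lies in a parallelogram of size $O(|I|)\times O(h)$ along a tangent line. Map this parallelogram to the unit square. All pieces but the last become bumps, and by Lemma~\ref{piece}(i) they contribute $O(\log^2T)$. The same bound holds for the last piece if $h_I|I|\lesssim T^{-2}$.

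Otherwise, in the new coordinates, split the last piece into $O(1)$ parts. Each part is either a bump or is supported within a small constant distance of a point of the curve. We call the latter \emph{main parts}. A bounded affine map brings a main part to the form in Lemma~\ref{piece}(ii). If $\varphi''<0$, we first reflect and subtract the part from its amplitude. Hence a main part contributes
\begin{equation}\label{first}
\lesssim T^\eps(1+\tau_I)^{71/114},\qquad\tau_I=T(h_I|I|)^{1/2}\lesssim T .
\end{equation}

{\bf Step 2.} To obtain $\gamma=71/114$ we need a partition of unity $\{\psi_I\}$ with $O(T^\eps\log T)$ regular intervals. Start from intervals $J$ of length $T^{-\eps}$. Let $U$ be the Taylor polynomial of $\varphi''$ of degree $\lceil3/\eps\rceil$ at the center of $J$. Then $(\varphi''-U)^{(j)}\lesssim_jT^{-3}|J|^{-j}$ on $3J$ for all $j\geqslant0$. If $U=0$, then $J$ is regular with height $T^{-2}$. Otherwise refine $J$ by a Whitney partition, in which the interval about $u$ has length a small constant times
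\[
\min\big(T^{-\eps},\,T^{-2}+\dist(u,\{\textrm{complex zeros of }U\})\big).
\]
This needs $O(\log T)$ intervals $I$. Those with $|I|\lesssim T^{-2}$ are regular with height $1$. For the others, factoring $U$ shows that $|U|\asymp K_I$ and $U^{(j)}\lesssim K_I|I|^{-j}$ on $2I$, for some number $K_I$. They are regular with height $K_I|I|^2$ if $K_I\geqslant T^{-2}$, and with height $T^{-2}$ if not. This proves the first assertion of the theorem.

{\bf Step 3.} Now let $\B$ be as in Theorem~\ref{thm2}. Suppose that the curvature vanishes to order $\omega-2>0$ at the point with tangent angle $\vartheta_*$. Then $\omega$ is even, $v=(\vartheta-\vartheta_*)^{1/(\omega-1)}$ is a smooth local coordinate on $\partial\B$, and $\varrho$ is $v^{2-\omega}$ times a smooth positive function of $v$. Hence, as $\vartheta\to\vartheta_*$,
\begin{equation}\label{flat}
(\log\varrho)''\sim\frac{\omega-2}{\omega-1}(\vartheta-\vartheta_*)^{-2},\qquad(\log\varrho)^{(j)}\lesssim_j|\vartheta-\vartheta_*|^{-j}\quad(j\geqslant1).
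\end{equation}
Call a boundary point \emph{special} if the curvature or $(\log\varrho)''$ vanishes there. By \eqref{flat} and the hypothesis, there are finitely many special points. In Step 1 use the Whitney partition relative to these points, stopped at length $T^{-2}$. It has $O(\log T)$ intervals. They are regular, with $h_I=1$ if $|I|\lesssim T^{-2}$ and $h_I=|I|^2\max_I|\varphi''|$ otherwise.

Let $p(\vartheta)$ be the boundary point with tangent angle $\vartheta$. Consider a main part $G$ centered at $p(\vartheta_0)$, and put
\[
\Delta=h_I/|I|,\qquad\vartheta_s=\vartheta_0+\Delta s,\qquad L(s)=\log\varrho(\vartheta_s).
\]
Then $\varrho(\vartheta_0)\Delta\asymp|I|$, and the distance from $\vartheta_0$ to the nearest special angle is $\asymp\Delta$. For $s$ in a fixed neighborhood of $0$ we have
\begin{equation}\label{L}
L'\lesssim1,\qquad|L''|\asymp\mu,\qquad L^{(j)}\lesssim_j\mu\quad(j\geqslant2).
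\end{equation}
Here $\mu\asymp\Delta^{m'+2}$ near a zero of $(\log\varrho)''$ of multiplicity $m'\leqslant m$, by Taylor's formula. Elsewhere $\mu=1$, by \eqref{flat} and compactness.

Define $N_s(n)=\varrho(\vartheta_s)^{-1}D_\Delta R_{-\vartheta_s}(n-p(\vartheta_s))$. Near the origin, $N_s(\partial\B)$ is the graph of a function $\phi_s$, parametrized by
\[
v\mapsto\int_0^v\exp\big(L(s+w)-L(s)\big)\Big(\cos(\Delta w),\frac{\sin(\Delta w)}\Delta\Big)\,dw .
\]
At the point with parameter $v$ we have $\phi_s''=\exp(L(s)-L(s+v))\cos^{-3}(\Delta v)$. So $\phi_s'''(0)=-L'(s)$, and by \eqref{L} $\phi_s$ is a $\mu$-family. The coefficients of $N_0N_s^{-1}$ have bounded derivatives in $s$. Thus, if the main parts were taken small enough, $G\circ N_s^{-1}$ is a function $F_s$ as in Proposition~\ref{local} for $|s|\leqslant c$, with $c>0$ a small constant.

For $T\leqslant t\leqslant2T$, the grid $N_s(x+t^{-1}R_{\theta+\vartheta_s}\Z^2)$ is a translate of $\Lambda_\theta/t'$, where $1/4\leqslant t'\leqslant4$ and
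\[
\Lambda_\theta=(T\varrho(\vartheta_0))^{-1}D_\Delta R_\theta\Z^2 .
\]
This lattice has density $\asymp\tau_I^2$ and does not depend on $s$. In the definition of $\|G\|_T$, replace $\theta$ by $\theta+\vartheta_s$ and average over $|s|\leqslant c$. For fixed $\theta$, split $\Lambda_\theta$ into cosets as in Lemma~\ref{piece} and apply Proposition~\ref{local} to the integral in $s$. Lemma~\ref{height}(ii) then improves \eqref{first} to
\[
\|G\|_T\lesssim T^\eps\big(1+\min(\tau_I^{71/114},\,\tau_I^{5/9}\mu^{-1/18})\big).
\]

If $\mu=1$, this is $O(T^{5/9+\eps})$. Near a zero of $(\log\varrho)''$ we have $\tau_I\asymp T\Delta^{3/2}$ and $\mu\gtrsim\Delta^{m+2}$, so the minimum is
\[
\lesssim\min\big(T^{71/114}\Delta^{71/76},\ T^{5/9}\Delta^{(13-m)/18}\big).
\]
For $m\leqslant13$ this is $O(T^{5/9})$. For $m>13$ it is largest at $\Delta=T^{-46/(38m+145)}$, where it equals $T^{\gamma(m)}$. Summing over the $O(\log T)$ intervals finishes the proof.
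\end{proof}

\begin{remarks}\label{examples}
In these examples we use the normal angle, which differs from the tangent angle by a constant. If $h$ is the support function, then $\varrho=h+h''$.

(1) For Randol's domain put $q=\omega/(\omega-1)\leqslant4/3$, $c=\cos\vartheta$, and $s=\sin\vartheta$. In the first quadrant $h=(c^q+s^q)^{1/q}$ and $\varrho=(q-1)(cs)^{q-2}h^{1-2q}$. Since $(\log h)''\leqslant\varrho/h\leqslant(q-1)/(2cs)^2$, we get
\[
(\log\varrho)''\geqslant\big(2-q-(2q-1)(q-1)/4\big)(cs)^{-2}>0 .
\]
So the order is $0$.

(2) For a noncircular ellipse $\varrho$ is a constant multiple of $h^{-3}$, where $h^2=a+b\cos2\vartheta$ and $0<|b|<a$. Then $(\log\varrho)''=6b(a\cos2\vartheta+b)h^{-4}$, whose zeros are simple.

(3) A multiple zero of $(\log\varrho)''$ is a condition of codimension two on the $5$-jet of $h$. By Thom's transversality theorem, the domains of order at most $1$ are open and dense among smooth domains of positive curvature.

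(4) Suppose that $\partial\B$ is analytic and $(\log\varrho)''$ vanishes to infinite order somewhere. By analytic continuation and \eqref{flat}, there is no flat point and $\log\varrho$ is linear. Being periodic, it is constant, so $\B$ is a disc. Every other analytic convex domain has finite order.
\end{remarks}

\appendix
\section{Several Known Results}

The first lemma is the decoupling theorem of Bourgain and Demeter~\cite{BD} for $k=2$, and that of Bourgain, Demeter, and Guth~\cite{BDG} for $k=3$. See \cite{GLYZ} for the latter in terms of Fourier supports.

\begin{lemma}\label{BDG}
Let $k\in\{2,3\}$ and $C\geqslant1$. For $0\leqslant j<A$ let $F_j\in L^{12}(\R^k)$ have Fourier support within $CA^{-3}$ of $\{(u,\ldots,u^k):|u-j/A|\leqslant C/A\}$. Then
\[
\Big\|\sum_jF_j\Big\|_{12}\lesssim_{\eps,C}A^{\eps+(3-k)/4}\Big(\sum_j\|F_j\|_{12}^2\Big)^{1/2}.
\]
\end{lemma}

The next lemma follows from Parseval's identity for the average over translations, and Siegel's mean value theorem~\cite{Sie} for the dual lattice.

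\begin{lemma}\label{siegel}
If $F\in C_c^\infty(\R^2)$, then
\[
\int\Big|\sum_{n\in\Lambda}F(n)\Big|^2d\nu_d(\Lambda)=d\int|F|^2+d^2\Big|\int F\Big|^2 .
\]
\end{lemma}

The last is the sixth derivative case of Heath-Brown~\cite[Theorem 1]{HB}.

\begin{lemma}\label{HB}
Let $N\geqslant1$, and let $f\in C^6[0,N]$ be real with $|f^{(6)}|\asymp\lambda>0$. Then
\[
\sum_{1\leqslant n\leqslant N}e(f(n))\lesssim_\eps N^{1+\eps}\big(\lambda^{1/30}+N^{-1/30}+N^{-1/15}\lambda^{-1/90}\big).
\]
\end{lemma}

\end{document}
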